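\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

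\title[Density of global solutions]{On the density of classical global solutions of nonlinear wave equations with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems of wave equations on $\R^{3+1}$ whose nonlinearity is built from the Lorentz invariant null form, that is, wave maps. We assume that the curvature of the target is nondegenerate, as it is for spheres and hyperbolic spaces. We prove that every smooth compactly supported map from spacetime to the target is a limit in $C^\alpha$, for all $\alpha<\frac12$, of smooth future global solutions which scatter. Consequently, compactly supported data of any size and shape are limits of scattering data in $C^\alpha\times C^{\alpha-1}$ if and only if they are null-homotopic. The exponent in the approximation theorem is sharp: for $\alpha>\frac12$ and any target, a smooth $C^\alpha$ limit of solutions is a solution. The main new point is that oscillations placed in the initial data can imitate an arbitrary external force.
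\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns large solutions of the system
\begin{equation}\label{WM}
\Box\phi^I+\Gamma^I_{JK}(\phi)\,\pa^\mu\phi^J\pa_\mu\phi^K=0,\qquad I=1,\dots,N,
\end{equation}
on $\R^{3+1}$, where $\Box=-\pa_t^2+\triangle$ and the coefficients $\Gamma^I_{JK}=\Gamma^I_{KJ}$ are smooth. The nonlinearity satisfies the null condition. We regard the coefficients as the Christoffel symbols of a torsion-free connection $D$ on an $N$-dimensional manifold $\M$, so that \eqref{WM} reads $D^\mu\pa_\mu\phi=0$. The two main examples are systems with constant coefficients on $\M=\R^N$ and wave maps into Riemannian manifolds. Small data give global solutions, and large data may blow up. We ask how much of the space of all data is reached by global classical solutions, and what such solutions can look like.

\subsection{Historical results}

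Global existence for small data under the null condition is due to Klainerman \cite{K} and Christodoulou \cite{Ch86}. For wave maps, smallness in the critical Sobolev space suffices, by the work of Tao \cite{Tao01} and Tataru \cite{Tat}. In two space dimensions there is also a large data theory; see Sterbenz and Tataru \cite{ST}. In three dimensions the energy is supercritical. Shatah \cite{Sh} found blow-up for the target $\mathbb S^3$, and its stability without symmetry is the subject of recent work of Donninger and Moscatelli \cite{DM}.

Several families of large global solutions are known. Building on Christodoulou's short pulse method \cite{Ch09} and on Wang and Yu \cite{WY}, Miao, Pei and Yu \cite{MPY} proved future global existence and scattering for outgoing pulses of width $\delta$ and amplitude $\delta^{1/2}$. Yang \cite{Y} obtained large energy from slow decay at infinity. Zhang and Zhou \cite{ZZ} gave an almost scale invariant smallness condition which admits short pulses, and Dong, Wyatt and Zhao \cite{DWZ} used short pulses for a supercritical equation. For wave maps there are perturbations of geodesic solutions \cite{Si} and solutions close to self-similar ones \cite{CK,BD}. In each case the data are restricted by a smallness condition or a special structure. To our knowledge, no earlier result produces global classical solutions of \eqref{WM} near an arbitrary large datum.

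The H\"older exponent $\frac12$ is familiar in one space dimension. Bringmann, L\"uhrmann and Staffilani \cite{BLS} proved local well-posedness of one-dimensional wave maps in $C^\alpha\times C^{\alpha-1}$ for $\alpha>\frac12$, and unboundedness of the first Picard iterate for spheres when $\alpha\le\frac12$. Curvature is also the source of Tao's earlier ill-posedness result \cite{Tao00}. Finally, Coron, Krieger and Xiang \cite{CKX} showed that wave maps on the circle can be steered between any two homotopic states by an external force. No force is used in the results below.

\subsection{The curvature condition and main results}

The curvature of $D$ is
\begin{equation}\label{curv}
R(a,b)z=(\pa_a\Gamma)(b,z)-(\pa_b\Gamma)(a,z)+\Gamma(a,\Gamma(b,z))-\Gamma(b,\Gamma(a,z)).
\end{equation}
We call it \emph{nondegenerate} at $q\in\M$ if the vectors $R(a,b)z$, with $a,b,z\in T_q\M$, span $T_q\M$.

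Fix a point $p\in\M$. A map into $\M$ is \emph{compactly supported} if it equals $p$ outside a compact set. Cauchy data are compactly supported if they equal $(p,0)$ outside a compact set. A smooth solution on $[0,\infty)\times\R^3$ with such data \emph{scatters} if $\phi(t)\to p$ uniformly and, in normal coordinates at $p$,
\[
\|\pa(\phi-\phi_+)(t)\|_{L^2(\R^3)}\to0\qquad(t\to\infty)
\]
for some finite energy solution of $\Box\phi_+=0$.

H\"older norms are measured through a fixed embedding of $\M$ in a Euclidean space. For $0<\alpha<1$, the space $C^{\alpha-1}(\R^3)$ consists of the distributions $f_0+\sum_i\pa_if_i$, normed by the infimum of $\|f_0\|_{L^\infty}+\sum_i\|f_i\|_{C^\alpha}$.

\begin{MainTheorem}
Let $\Phi:\R^{3+1}\to\M$ be any smooth compactly supported map, and suppose that the curvature is nondegenerate on its image. Then there are smooth solutions $\phi_n$ of \eqref{WM} on $[0,\infty)\times\R^3$, with data supported in a fixed ball, such that each $\phi_n$ scatters and, for all $0<\alpha<\frac12$,
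\[
\|\phi_n-\Phi\|_{C^\alpha([0,\infty)\times\R^3)}\to0 .
\]
In addition, $\|\pa_t\phi_n(t)-\pa_t\Phi(t)\|_{C^{\alpha-1}(\R^3)}\to0$ for every $t\ge0$.
\end{MainTheorem}

The map $\Phi$ is not required to be small or symmetric, or to satisfy any equation. Restricting to $t=0$, we identify the smooth data in the closure of the set of scattering data.

\begin{corollary}\label{cor}
Suppose that the curvature of $\M$ is everywhere nondegenerate, and let $0<\alpha<\frac12$. Smooth compactly supported data $(\phi_0,\phi_1)$ are a limit in $C^\alpha\times C^{\alpha-1}$ of data of scattering solutions if and only if $\phi_0$ represents the trivial class in $\pi_3(\M,p)$. In particular, if $\pi_3(\M,p)=0$, scattering data are dense among all smooth compactly supported data.
\end{corollary}

The range of exponents in the Main Theorem cannot be extended beyond $\frac12$, for any target.

\begin{theorem}\label{rigid}
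Let $D$ be any torsion-free connection and let $\frac12<\alpha<1$. Let $\phi_n$ be smooth solutions of \eqref{WM} on an open subset of $\R^{3+1}$. If they are locally bounded in $C^\alpha$ and converge locally uniformly to a smooth map $\Phi$, then $\Phi$ solves \eqref{WM}.
\end{theorem}

\begin{remark}[Examples]
On a Riemannian manifold, a vector orthogonal to all $R(a,b)z$ lies in the kernel of the Ricci tensor. So the Main Theorem applies whenever the Ricci tensor is nondegenerate. This covers spheres and hyperbolic spaces of dimension at least two, and all metrics of positive or negative Ricci curvature.

An example with constant coefficients is
\[
\Box\phi+\overline{\pa^\mu\phi\,\pa_\mu\phi}=0,\qquad \phi:\R^{3+1}\to\mathbb C,
\]
for which $R(a,b)z=(\bar ab-\bar ba)z$. Real solutions satisfy $\Box e^\phi=0$ and can blow up in finite time. Nevertheless every smooth compactly supported datum is a limit of scattering data.
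\end{remark}

\begin{remark}[Necessity of curvature]
Suppose that an open subset of $\M$ carries a nonconstant function $f$ with $Ddf=0$. Then $\Box f(\phi)=0$ for solutions with values in this set, and this identity survives uniform limits. So some curvature condition is needed.

For locally symmetric Riemannian targets our condition is exactly the right one. Indeed, the vectors orthogonal to all $R(a,b)z$ form a parallel flat subbundle. If it is nonzero, its local parallel sections are gradients of such functions $f$.
\end{remark}

\subsection{Notations}\label{notation}

The construction takes place in the coordinates
\begin{equation}\label{inv}
X=(T,Y)=\frac{(-t,x)}{t^2-|x|^2},\qquad \Omega=T^2-|Y|^2=\frac1{t^2-|x|^2}.
\end{equation}
This inversion maps $\{t>|x|\}$ conformally onto $\{T<-|Y|\}$ and preserves the time orientation. In these coordinates we set
\[
u=\tfrac12(T-Y_3),\qquad v=\tfrac12(T+Y_3),\qquad y=(Y_1,Y_2).
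\]
Then $\pa_u=\pa_T-\pa_{Y_3}$, $\pa_v=\pa_T+\pa_{Y_3}$ and $\Box_X=-\pa_u\pa_v+\triangle_y$.

We work on the slab $\Sigma=[-2,0]\times\R^3$. A \emph{ray} is an integral curve of $\pa_v$ in $\Sigma$. The point $(t,x)=(1,0)$ corresponds to $X=(-1,0)$. The ray through it starts at $(-2,0,0,-1)$, where $\Omega=3$ and $t=\frac23$. Fix an open ball $\cB\subset\{T=-2\}$ about this starting point, so small that $\Omega>0$ and $t<\frac34$ on $\overline\cB$.

Let $\cC$ be the union of the rays starting in $\cB$. Let $J\supset\cC$ be the causal future of $\overline\cB$ in $\Sigma$, which is compact. Functions in $C_c^\infty(\cB)$ are extended to be constant along rays, so they are functions of $(u,y)$. We put
\[
\tn{\zeta}_\alpha=\|\zeta\|_{C^\alpha(\Sigma)}+\|\pa_v\zeta\|_{L^\infty(\Sigma)}.
\]

A \emph{wave--transport system} is a system with smooth right-hand sides of the form
\[
\Box_X\zeta=f(X,\zeta,\pa\zeta,a),\qquad \pa_va=g(X,\zeta,\pa\zeta,a).
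\]
It is a semilinear symmetric hyperbolic system for $(\zeta,\pa\zeta,a)$, with propagation speed one. We use the following standard facts; see \cite{Ra}.
\begin{itemize}
\item Linear systems of this type can be solved on all of $\Sigma$.
\item A solution with smooth data stays smooth as long as $(\zeta,\pa\zeta,a)$ stays bounded.
\item (Cauchy stability.) Suppose that a smooth solution exists on $\Sigma$. Perturb $f$ and $g$ by terms which tend to zero in $C^\infty_{\rm loc}$ and vanish on this solution outside $J$. Then the perturbed solutions with the same data eventually exist on $\Sigma$ and are unchanged outside $J$, and $(\zeta,\pa\zeta,a)$ converges uniformly.
\end{itemize}

\subsection{Comments on the proof}

Any map $\Phi$ solves \eqref{WM} with some force on the right-hand side. We produce this force from oscillations in the data. The inversion \eqref{inv} first turns global existence and scattering into existence on $\Sigma$. There are then three steps.

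\begin{itemize}
\item \underline{Step 1} A wave train of amplitude $\eps$ and wavelength $\eps^2$ in $u$ sweeps out area in the target at a rate of order one. Through the curvature, this area exerts a force on the mean field. We obtain an extended system which contains a free bivector $c(u,y)$. This freedom is not enough, because $c$ is constant along rays.

\item \underline{Step 2} We let $c$ itself oscillate, with wavelength $\eps^2$ in $u$ and $\eps$ in $y$, and add a second wave with the same phase. This wave diffracts and $c$ does not. The two therefore beat along each ray, at a frequency which we can choose. Superposing the beats gives a control which is an arbitrary function of all four variables.

\item \underline{Step 3} We find the control which produces the required force by solving a linear ordinary differential equation along the rays. Only this step uses the nondegeneracy of the curvature.
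\end{itemize}

\subsubsection{Main features of the proof}
The linearized equations about the oscillating solutions have coefficients of size $\eps^{-1}$. The usual energy estimate would lose a factor $e^{C/\eps}$. The null structure makes every large coefficient a $u$-derivative of a small one, up to bounded terms. A change of unknowns then gives a symmetric hyperbolic system with bounded coefficients. Steps 1 and 2 both follow from the resulting Proposition \ref{avg}.

Several ideas come from elsewhere. The conformal reduction is Christodoulou's \cite{Ch86}. Generating brackets by fast oscillations is classical in control theory \cite{KJ}, and the successive enlargement of the controls is in the spirit of Agrachev and Sarychev \cite{AS}. Our scaling is that of diffractive geometric optics \cite{JMR}, and we pass from accurate approximate solutions to exact ones as in \cite{Gu}. Effective sources created by oscillations also occur for the Einstein equations \cite{HL}. The proof of Theorem \ref{rigid} uses Young's inequality \cite{Yo} and a dyadic argument modelled on the sewing and reconstruction lemmas \cite{Gub,H}. The contrast between our two theorems resembles that for isometric embeddings \cite{CDS}, although all our solutions are smooth.

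\subsubsection{Comparison with the previous work \cite{MPY}}
With $\delta=\eps^2$, each period of our wave train has the width and amplitude of the pulse in \cite{MPY}. That work follows one pulse and shows that it leaves a small field behind. We use about $\delta^{-1}$ pulses, so that their effects add up to a quantity of order one, and we prescribe this quantity.

The theorem of \cite{MPY} allows all constant coefficient null forms, whereas we treat only the Lorentz invariant one. As there, the solutions are global to the future. We give no uniform bound on their energies. We do not decide the endpoint $\alpha=\frac12$ of the Main Theorem, or whether Corollary \ref{cor} holds for some $\alpha\ge\frac12$.

\subsubsection{Outline of the paper}
Section \ref{sec2} reduces the Main Theorem and Corollary \ref{cor} to a statement on $\Sigma$. Section \ref{sec3} constructs exact oscillatory solutions. Section \ref{sec4} carries out the three steps. Section \ref{sec5}, which is independent of the others, proves Theorem \ref{rigid}.

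\section{Reduction to a compact region}\label{sec2}

Consider on $\Sigma$ the following system for $\zeta$ with values in $\R^N$:
\begin{equation}\label{local}
\Box_X\zeta+\Gamma(X,\zeta)(\pa^\mu\zeta,\pa_\mu\zeta)+B^\mu(X,\zeta)\pa_\mu\zeta+C(X,\zeta)=0 .
\end{equation}
Its coefficients are smooth and compactly supported in $\Sigma\times\R^N$, and $\Gamma$ is symmetric. For fixed $X$, formula \eqref{curv} defines the curvature $R(X,\zeta)$ of $\Gamma(X,\cdot)$. We write $C_0=C(\cdot,0)$.

\begin{proposition}\label{localprop}
Suppose that $C_0$ has compact support in $\cC$. Let $\Xi$ be the union of the ray segments joining $\cB$ to $\supp C_0$, and suppose that $R(X,0)$ is nondegenerate for $X\in\Xi$. Then for every $0<\alpha<\frac12$ there are smooth solutions of \eqref{local} on $\Sigma$, supported in $J$, with $\tn\zeta_\alpha$ arbitrarily small.
\end{proposition}

We prove this in Sections \ref{sec3} and \ref{sec4}. Here we derive the global statements from it.

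\subsection{The equation in inverted coordinates}

Equation \eqref{WM} is invariant under translations and dilations. We may therefore assume that the initial time is some $t_0>\frac34$, and that $\supp\Phi$ is so close to $(1,0)$ that its image under \eqref{inv} lies in $\cC\cap\{-2<T<-|Y|\}$. We regard $\Phi$ as a map on $\Sigma$, equal to $p$ outside this image.

The physical metric is $\Omega^{-2}(-dT^2+dY^2)$. Hence \eqref{WM} becomes
\begin{equation}\label{conf}
\mathcal T(\phi):=D^\mu\pa_\mu\phi-2\Omega^{-1}\pa^\mu\Omega\,\pa_\mu\phi=0,
\end{equation}
with all derivatives taken in $X$. Choose a smooth frame $\varpi(X):\R^N\to T_{\Phi(X)}\M$ on $\Sigma$. For $X$ near $J$ and small $\zeta$, set
\[
\Psi(X,\zeta)=\exp_{\Phi(X)}\big(\Omega(X)\varpi(X)\zeta\big).
\]
Where $\Omega\neq0$, the map $\Psi(X,\cdot)$ is a local diffeomorphism. By the chain rule, the equation
\[
(\pa_\zeta\Psi)^{-1}\,\mathcal T\big(\Psi(X,\zeta(X))\big)=0
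\]
has the form \eqref{local}, where $\Gamma(X,\cdot)$ is the pull-back of $D$ by $\Psi(X,\cdot)$.

The coefficients extend smoothly across $\Omega=0$. Indeed, $\Phi=p$ near this set, so in normal coordinates at $p$ we have $\phi=\Omega\psi$ with $\psi=\varpi\zeta$. Let $\Gamma_p$ denote the Christoffel symbols in these coordinates, evaluated at $\Omega\psi$. Since $\Box_X\Omega=-8$ and $\pa^\mu\Omega\,\pa_\mu\Omega=-4\Omega$, we have
\[
\Omega^{-1}\mathcal T(\Omega\psi)=\Box_X\psi+\Omega\,\Gamma_p(\pa^\mu\psi,\pa_\mu\psi)+2\pa^\mu\Omega\,\Gamma_p(\psi,\pa_\mu\psi)-4\Gamma_p(\psi,\psi).
\]
We cut off the coefficients outside a neighbourhood of $J\times\{0\}$. This does not affect uniformly small solutions supported in $J$.

The function $C_0=(\Omega\varpi)^{-1}\mathcal T(\Phi)$ is supported in $\supp\Phi$. By convexity of the cone, $\Omega>0$ on $\Xi$. Moreover,
\[
R(X,0)(a,b)z=\Omega^2\,\varpi^{-1}R_\M(\varpi a,\varpi b)\varpi z .
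\]
Thus Proposition \ref{localprop} applies. By a diagonal choice we obtain solutions $\zeta_n$ with $\tn{\zeta_n}_\alpha\to0$ for all $\alpha<\frac12$.

\subsection{Proof of the Main Theorem}

Let $J'$ be the causal future of $\overline\cB$ in the physical spacetime. It corresponds to $J\cap\{T<-|Y|\}$. On $\{t\ge t_0\}$, define $\phi_n=\Psi(X,\zeta_n(X))$ in $J'$ and $\phi_n=p$ elsewhere.

Since $t<t_0$ on $\overline\cB$, every point of $J'\cap\{t\geq t_0\}$ has $T>-2$. Also $\Psi(X,\zeta_n(X))=p$ outside $J$. Hence $\phi_n$ is a smooth solution of \eqref{WM} on $\{t\ge t_0\}$, and its data are supported in a fixed ball.

The set $J'$ lies in a convex region $\{t-|x|\ge c\}$ with $c>0$. In this region,
\begin{equation}\label{lip}
\Omega\lesssim t^{-1},\qquad|\pa_{t,x}\Omega|\lesssim t^{-1},\qquad|\pa_{t,x}X|\lesssim1 .
\end{equation}
In particular the inversion is Lipschitz there. Since $\phi_n-\Phi=\Psi(X,\zeta_n)-\Psi(X,0)$, it follows that $\phi_n\to\Phi$ in $C^\alpha(\{t\ge t_0\})$.

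Fix $t\ge t_0$. The null vector $\pa_v$ is transversal to the time slice. Near the compact section of $J'$ we can therefore write $\pa_t=h\pa_v+\sum_iV^i\pa_{x_i}$ with smooth coefficients. Now $\pa_v(\phi_n-\Phi)\to0$ uniformly, and $V^i\pa_{x_i}(\phi_n-\Phi)\to0$ in $C^{\alpha-1}$. This gives the convergence of the time derivatives.

Finally, fix $n$. For large $t$ we have $\phi_n=\Omega\varpi\zeta_n$ on $J'$ in normal coordinates at $p$. By \eqref{lip}, $|\phi_n|+|\pa\phi_n|\lesssim_n t^{-1}$. The Christoffel symbols vanish at $p$, so $|\Box\phi_n|\lesssim_nt^{-3}$ and
\[
\|\Box\phi_n(t)\|_{L^2}\lesssim_nt^{-3/2}.
\]
This is integrable in time, so $\phi_n$ scatters by Duhamel's formula. \qed

\subsection{Proof of Corollary \ref{cor}}

Suppose that $\phi_0$ is null-homotopic. Choose a smooth compactly supported homotopy $h(s,x)$, $s\geq0$, equal to $\phi_0$ for $s\le1$ and to $p$ for $s\ge2$. Let $\kappa\in C_c^\infty(\R)$ equal $1$ near $0$, and let $\delta>0$ be small. Put
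\[
\Phi(t,\cdot)=\exp_{\phi_0}\big(t\kappa(t/\delta)\phi_1\big)\quad(|t|\le1),\qquad \Phi(t,\cdot)=h(|t|,\cdot)\quad(|t|\geq1).
\]
This map has Cauchy data $(\phi_0,\phi_1)$, and the Main Theorem applies to it.

Conversely, a scattering solution is a compactly supported homotopy from its initial map to a map with values in a coordinate ball. Its initial map is thus null-homotopic. The same is true of $\phi_0$, because every map sufficiently close to $\phi_0$ in the uniform norm is homotopic to it. \qed

\section{Oscillatory solutions}\label{sec3}

\subsection{The extended system and its profiles}

In null coordinates, \eqref{local} reads
\begin{equation}\label{null}
\cW(\zeta):=\zeta_{uv}-\triangle_y\zeta-K\zeta_u-F=0,
\end{equation}
where
\[
K=B^u-\Gamma(\zeta_v,\cdot),\qquad F=\Gamma(\nabla_y\zeta,\nabla_y\zeta)+B^v\zeta_v+B^y\cdot\nabla_y\zeta+C .
\]
The null structure is the fact that $\zeta_u$ occurs linearly, with a coefficient depending only on $(X,\zeta,\zeta_v)$.

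For a function $Z(X,\zeta,\zeta_v)$, let $Z'[w]=Z_\zeta w+Z_{\zeta_v}\pa_vw$ denote its linearization. For $a,b\in\R^N$, define
\[
\beta(a,b)=(K_\zeta a)b-\Gamma(Ka,b),\qquad \cH(a\wedge b)=\beta(a,b)-\beta(b,a).
\]
Thus $\cH(X,\zeta,\zeta_v)$ is a linear map $\Lambda^2\R^N\to\R^N$. The part of $\beta(a,b)$ containing $\zeta_v$ is $-(\pa_a\Gamma)(b,\zeta_v)+\Gamma(b,\Gamma(a,\zeta_v))$. By \eqref{curv},
\begin{equation}\label{HR}
\cH(a\wedge b)=-R(a,b)\zeta_v+\text{terms independent of }\zeta_v .
\end{equation}
Matrices act on bivectors in three ways:
\begin{gather*}
e\cdot(a\wedge b)=ea\wedge eb,\qquad (G,e)\cdot(a\wedge b)=Ga\wedge eb+ea\wedge Gb,\\
K\circ(a\wedge b)=Ka\wedge b+a\wedge Kb .
\end{gather*}
All multilinear expressions are extended complex multilinearly.

Given a \emph{control} $c\in C_c^\infty(\cB;\Lambda^2\R^N)$, we consider the \emph{extended system} for $\zeta$ and an $N\times N$ matrix $e$:
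\begin{equation}\label{E}
\cW(\zeta)=\cH(e\cdot c),\qquad \pa_ve=Ke .
\end{equation}
When $c=0$, its first equation is \eqref{null}. Let $E$ be the invertible matrix determined by $\pa_vE=K(X,0,0)E$ and $E|_{T=-2}=\mathrm{Id}$. A solution of any system below is called \emph{admissible} if it is smooth on $\Sigma$, and if $e-E$ and all the other unknowns are supported in $J$.

Let $\iota$ range over a finite set. Fix distinct integers $m_\iota>0$, integers $n_\iota\ge0$, and real bivectors $c^0,a_\iota\in C_c^\infty(\cB;\Lambda^2\R^N)$. Put $\ell_\iota=n_\iota^2/m_\iota$. A \emph{profile} is an admissible solution $(\zeta,e,W_\iota,G_\iota)$, with complex vectors $W_\iota$ and complex matrices $G_\iota$, of the system
\begin{equation}\label{P1}
\begin{gathered}
\pa_ve=Ke,\qquad \pa_vG_\iota=KG_\iota+K'[W_\iota]e,\\
\pa_vW_\iota=(K+i\ell_\iota)W_\iota-\frac{2i}{m_\iota}\cH(e\cdot a_\iota),
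\end{gathered}
\end{equation}
\begin{equation}\label{P2}
\begin{split}
\cW(\zeta)=\cH(e\cdot c^0)+\sum_\iota\Big\{&\frac{m_\iota}4\im\cH(W_\iota\wedge\overline{W_\iota})+\cH\big((\re G_\iota,e)\cdot a_\iota\big)\\
&+\cH'[\re W_\iota](e\cdot a_\iota)+\Gamma\big(\cH(e\cdot a_\iota),\re W_\iota\big)\Big\}.
\end{split}
\end{equation}

\begin{proposition}\label{avg}
Given a profile, for all small $\eps>0$ the system \eqref{E} with control
\[
c=c^0+\frac2\eps\sum_\iota a_\iota\cos\Big(\frac{m_\iota u}{\eps^2}+\frac{n_\iota y_1}\eps\Big)
\]
has an admissible solution $(\zeta^\eps,e^\eps)$ such that $\tn{\zeta^\eps-\zeta}_\alpha\lesssim\eps^{1-2\alpha}$ for $0<\alpha<\frac12$.
\end{proposition}

The rest of this section proves the proposition. Constants may depend on the profile but not on $\eps$.

Let $\cO$ be the class of families of the form $f(\eps,X,u/\eps^2,y_1/\eps)$, where $f(\eps,X,\theta,\sigma)$ is smooth up to $\eps=0$ and $2\pi$-periodic in $\theta$ and $\sigma$. Such families are uniformly bounded on $J$. The operators $\pa_v$, $\eps\nabla_y$ and $\eps^2\pa_u$ preserve $\cO$. We also put
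\[
\cA=C^\infty(\Sigma)+\eps\cO,\qquad \cS=\pa_u(\eps\cO)+\cO .
\]
The class $\cA$ is preserved by $\pa_v$ and by composition with smooth functions. Furthermore,
\begin{equation}\label{rules}
\nabla_y\cA\subset\cO,\qquad \pa_u\cA\subset\cS,\qquad \eps\cS\subset\cO,\qquad \cA\,\cS\subset\cS .
\end{equation}
The last inclusion follows from $a\,\pa_u(\eps b)=\pa_u(\eps ab)-(\eps a_u)b$. Since $m_\iota\ne0$, the control $c$ belongs to $\cS$.

\subsection{Approximate solutions}

\begin{lemma}\label{approx}
For every $k$ there is $(\zeta^a,e^a)\in\cA$, equal to $(0,E)$ outside $J$, which solves \eqref{E} up to errors in $\eps^k\cO$ and satisfies $\zeta^a-\zeta\in\eps\cO$.
\end{lemma}

\begin{proof}
Write $\langle\cdot\rangle$ for the mean over $(\theta,\sigma)$. Put $\vartheta_\iota=m_\iota\theta+n_\iota\sigma$ and $c^1=2\sum a_\iota\cos\vartheta_\iota$. We substitute into \eqref{E} the expression
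\[
U^0(X)+\eps U^1(X,\theta,\sigma),\qquad U^j=(\zeta^j,e^j),\qquad\langle U^1\rangle=0,
\]
replacing $\pa_u$ by $\pa_u+\eps^{-2}\pa_\theta$ and $\pa_{y_1}$ by $\pa_{y_1}+\eps^{-1}\pa_\sigma$. Let $\cR_1$ and $\cR_2$ be the errors in the two equations. The four quantities
\begin{equation}\label{four}
\eps(\cR_1-\langle\cR_1\rangle),\qquad\eps^{-1}(\cR_2-\langle\cR_2\rangle),\qquad\langle\cR_2\rangle,\qquad\langle\cR_1\rangle
\end{equation}
are smooth up to $\eps=0$. With coefficients evaluated at $\zeta^0$, their values at $\eps=0$ are
\begin{align*}
\cP_1&=\pa_\theta(\pa_v-K)\zeta^1-\pa_\sigma^2\zeta^1-\cH(e^0\cdot c^1),\\
\cP_2&=(\pa_v-K)e^1-K'[\zeta^1]e^0,\\
\cP_3&=(\pa_v-K)e^0,\\
\cP_4&=\cW(\zeta^0)-\cH(e^0\cdot c^0)-\big\langle\Gamma(\pa_\sigma\zeta^1,\pa_\sigma\zeta^1)+K'[\zeta^1]\pa_\theta\zeta^1\big\rangle\\
&\qquad-\big\langle\cH'[\zeta^1](e^0\cdot c^1)+\cH((e^1,e^0)\cdot c^1)\big\rangle .
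\end{align*}

\emph{The leading order.} Take $U^0=(\zeta,e)$ and $U^1=\re\sum_\iota(W_\iota,G_\iota)\exp(i\vartheta_\iota)$. The equations $\cP_1=\cP_2=\cP_3=0$ are then \eqref{P1}.

Different modes do not interact in $\cP_4$, because the $m_\iota$ are positive and distinct. We drop the index $\iota$. By \eqref{P1},
\[
K'[W]\overline W=\beta(W,\overline W)-\Gamma\Big(i\ell W-\frac{2i}m\cH(e\cdot a),\overline W\Big).
\]
Hence one mode contributes to the first mean in $\cP_4$ the amount
\begin{multline*}
\frac{n^2}2\Gamma(W,\overline W)+\frac12\re\big(-im\,K'[W]\overline W\big)\\
=\frac{n^2-m\ell}2\Gamma(W,\overline W)+\frac m4\im\cH(W\wedge\overline W)+\Gamma\big(\cH(e\cdot a),\re W\big).
\end{multline*}
The first term on the right vanishes. The second mean in $\cP_4$ supplies the other two terms in the braces of \eqref{P2}. Thus $\cP_4=0$.

\emph{Higher orders.} We now take for $U^0$ and $U^1$ formal power series in $\eps$ with these leading terms, and require \eqref{four} to vanish to all orders. At order $j\ge1$, the new coefficients $(\dot U^0,\dot U^1)$ must solve the linearization of $(\cP_1,\dots,\cP_4)$, with a right-hand side determined by the earlier coefficients.

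By induction, this right-hand side is supported in $J$, and its first two components are trigonometric polynomials in $(\theta,\sigma)$ of mean zero. Here we use that $F$ is polynomial in $\nabla_y\zeta$. We seek $\dot U^1$ with the frequencies of these polynomials together with the frequencies $\pm(m_\iota,n_\iota)$.

At the frequency $(m,n)\ne(0,0)$, the linearization of $\cP_1$ is
\[
im(\pa_v-K)\dot\zeta^1_{mn}+n^2\dot\zeta^1_{mn}
\]
plus terms linear in $(\dot U^0,\pa_v\dot\zeta^0)$. These extra terms occur only at the frequencies $\pm(m_\iota,n_\iota)$. If $m=0$, the equation gives $\dot\zeta^1_{0n}$ explicitly. If $m\ne0$, it is a transport equation, which we also use to eliminate $\pa_v\dot\zeta^1_{mn}$ from the other equations.

What remains is a finite linear wave--transport system, with wave unknown $\dot\zeta^0$ and transported unknowns $\dot e^0$, $\dot\zeta^1_{mn}$ $(m\neq0)$ and $\dot e^1_{mn}$. We solve it with zero data. The resulting coefficients $(\dot U^0,\dot U^1)$ are real, smooth and supported in $J$. Truncating the series at a sufficiently high order proves the lemma.
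\end{proof}

\subsection{Main a priori estimates}

We linearize \eqref{E} at $(\zeta^a,e^a)$ and denote the unknowns by $(z,h)$. The only unbounded factors in the coefficients are $\zeta^a_u$ and $c$. Both belong to $\cS$, and they occur linearly, multiplied by elements of $\cA$. By \eqref{rules}, the linearized system has the form
\begin{equation}\label{lin}
\begin{split}
z_{uv}-\triangle_yz&=Kz_u+S_1z_v+S_2z+S_3h+O_1\cdot\nabla_yz+f_1,\\
h_v&=Kh+A_1z_v+A_2z+f_2,
\end{split}
\end{equation}
with $K,A_1,A_2\in\cA$, $S_1,S_2,S_3\in\cS$ and $O_1\in\cO$. Let $\|\cdot\|$ be the norm of $C([-2,0];H^2(\R^3))$.

\begin{lemma}\label{energy}
Let $\eps$ be small and let $f_1,f_2$ be supported in $J$. The solution of \eqref{lin} with zero data is supported in $J$ and satisfies
\[
\|(z,\pa z,h)\|\lesssim\eps^{-6}\|(f_1,f_2)\| .
\]
\end{lemma}

\begin{proof}
The support property is finite speed of propagation. For the estimate we may assume that $f_1$ and $f_2$ are smooth. We write $\cO[\dots]$ for a linear combination of the listed quantities with coefficients in $\cO$.

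Let $h_0$ solve $\pa_vh_0=Kh_0+f_2$ with zero data. Put
\[
\eta=h-A_1z-h_0,\qquad Z=(z,\eta),\qquad f=f_1+S_3h_0 .
\]
Then
\begin{equation}\label{eta}
\eta_v=A_3Z,\qquad A_3\in\cA .
\end{equation}
Write $Kz_u=\pa_u(Kz)-K_uz$ and use the definition of $\cS$. We find $P_1,P_2\in\eps\cO$ such that
\begin{gather*}
z_{uv}-\triangle_yz=Q+\cO[z_v,\nabla_yz,Z]+f,\\
Q=\pa_u(Kz)+(\pa_uP_1)z_v+(\pa_uP_2)Z .
\end{gather*}
Note that $\eps Q=\cO[\eps z_u,z_v,Z]$ and $\nabla_yP_1,\nabla_yP_2,\nabla_yK\in\cO$.

We introduce the unknowns
\begin{align*}
V_1&=(1-P_1)z_v-Kz-P_2Z,& V_2&=(1-P_1)\nabla_yz,\\
V_3&=\eps z_u,& V_4&=\eps\nabla_yz,
\end{align*}
together with $V_5=(z,\eta,\nabla_y\eta,\eps\eta_u)$, and put $V=(V_1,\dots,V_5)$. For small $\eps$, the matrix $1-P_1$ has an inverse in $\cO$. Hence $Z$, $z_v$, $\nabla_yZ$ and $\eps Z_u$ are all $\cO[V]$.

The large term $Q$ cancels when we differentiate $V_1$:
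\begin{align*}
\pa_uV_1&=(1-P_1)z_{uv}-Q-P_2Z_u\\
&=(1-P_1)\triangle_yz-P_1Q-P_2Z_u+\cO[V,f]\\
&=\operatorname{div}_yV_2+\cO[V,f].
\end{align*}
The other unknowns satisfy
\begin{align*}
\pa_vV_2&=\nabla_yV_1+\cO[V],& \pa_vV_3&=\operatorname{div}_yV_4+\cO[V,f],\\
\pa_uV_4&=\nabla_yV_3,& \pa_vV_5&=\cO[V].
\end{align*}
For the last equation, apply $\nabla_y$ and $\eps\pa_u$ to \eqref{eta} and use \eqref{rules}.

Recall that $\pa_u=\pa_T-\pa_{Y_3}$ and $\pa_v=\pa_T+\pa_{Y_3}$. The five equations therefore form a symmetric hyperbolic system with constant principal part and zeroth order coefficients in $\cO$. Its data vanish. The operators $\eps^2\pa_Y$ preserve $\cO$, so the energy estimate holds uniformly in $\eps$ for the norm
\[
\|g\|_\eps=\sup_T\sum_{|\gamma|\le2}\|(\eps^2\pa_Y)^\gamma g(T)\|_{L^2(\R^3)} .
\]
The same is true of the equation for $h_0$. We obtain
\[
\|h_0\|_\eps\lesssim\|f_2\|_\eps,\qquad\|V\|_\eps\lesssim\|f\|_\eps\lesssim\eps^{-1}\|(f_1,f_2)\| .
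\]
Recovering $z_u$ from $V_3$ costs a factor $\eps^{-1}$, and $\|g\|\lesssim\eps^{-4}\|g\|_\eps$. This proves the lemma.
\end{proof}

\subsection{Existence based on the a priori estimates}

We look for a solution of \eqref{E} of the form $(\zeta^a+z,e^a+h)$, where $(z,h)$ has zero data. It must solve \eqref{lin}, with $(f_1,f_2)$ the sum of two terms. The first is the error of Lemma \ref{approx}, whose norm is $O(\eps^{k-4})$. The second is a Taylor remainder, at least quadratic in $(z,\pa z,h)$.

The space $H^2(\R^3)$ is an algebra, and the nonlinearities are polynomial in $(\pa\zeta,e,c)$ with smooth coefficients depending on $(X,\zeta)$. Hence, on the ball $\|(z,\pa z,h)\|\le r\le1$, the remainder has Lipschitz constant $O(\eps^{-k_0}r)$, where $k_0$ does not depend on $k$.

Take $r=\eps^{k_0+7}$ and $k=k_0+18$. By Lemma \ref{energy}, for small $\eps$ the iteration is a contraction on the functions in this ball which are supported in $J$. The fixed point gives a solution of \eqref{E}. It is smooth by persistence of regularity, and so it is admissible.

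For $g\in\cO$ supported in $J$ we have $|\eps g|+|\pa_v(\eps g)|\lesssim\eps$ and $|\pa(\eps g)|\lesssim\eps^{-1}$. Interpolation gives $\tn{\eps g}_\alpha\lesssim\eps^{1-2\alpha}$. This applies to $\zeta^a-\zeta$, while $\|z\|_{C^1}\lesssim r$. Proposition \ref{avg} follows. \qed

\section{Construction of the force}\label{sec4}

Fix $0<\alpha<\frac12$. Let $\mathcal Z$ be the closure, in the norm $\tn\cdot_\alpha$, of the set of smooth solutions of \eqref{null} on $\Sigma$ supported in $J$. Proposition \ref{localprop} asserts that $0\in\mathcal Z$.

In this section $I=(j,k)$ ranges over the pairs $1\le j<k\le N$, and $\mathbf e_I$ is the standard basis of $\Lambda^2\R^N$. We write $e_j$ for the columns of $e$, and $e_I=e\cdot\mathbf e_I=e_j\wedge e_k$.

\subsection{Controls which are constant along rays}

\begin{lemma}\label{step1}
If $(\zeta,e)$ is an admissible solution of \eqref{E}, for any control $c$, then $\zeta\in\mathcal Z$.
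\end{lemma}

\begin{proof}
Write $c=\sum c^I\mathbf e_I$, and choose $\kappa\in C_c^\infty(\cB)$ equal to $1$ on $\supp c$. We use one mode for each $I=(j,k)$, with distinct $m_I>0$ and with $n_I=0$, $a_I=0$, $c^0=0$. Set
\[
W_I=\kappa e_j-\frac{2i}{m_I}c^Ie_k .
\]
Then $\pa_vW_I=KW_I$ and $\frac{m_I}4\im(W_I\wedge\overline{W_I})=c^Ie_I$. Define $G_I$ by its linear equation in \eqref{P1}, with zero data. Equation \eqref{P2} now coincides with the first equation of \eqref{E}, so we have a profile.

The control that Proposition \ref{avg} assigns to this profile is zero. The functions $\zeta^\eps$ therefore solve \eqref{null}, and they converge to $\zeta$.
\end{proof}

\subsection{Controls which vary along rays}

Let $b^I:\Sigma\to\R^N$ be smooth functions with compact support in $\cC$, and put $\chi^I=eb^I$. We consider the following system for $\zeta$, $e$ and a bivector $\omega$:
\begin{equation}\label{E2}
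\begin{split}
\cW(\zeta)&=\cH(\omega)+\sum_I\Big(\cH'[\chi^I](e_I)+\Gamma\big(\cH(e_I),\chi^I\big)\Big),\\
\pa_v\omega&=K\circ\omega+\sum_I\Big(\chi^I\wedge\cH(e_I)+K'[\chi^I]\circ e_I\Big),\\
\pa_ve&=Ke .
\end{split}
\end{equation}
Since $\pa_v\chi^I=K\chi^I+e\,\pa_vb^I$, this is a wave--transport system.

\begin{lemma}\label{step2}
Let $(\zeta,e,\omega)$ be an admissible solution of \eqref{E2} such that, on $\{T=-2\}$, $e=\mathrm{Id}$ and $\omega\in C_c^\infty(\cB)$. Then $\zeta\in\mathcal Z$.
\end{lemma}

\begin{proof}
\emph{Reduction to finitely many frequencies.} In the coordinates $(u,y,T)$, extend each $b^I$ to a smooth $2\pi$-periodic function of $T$, supported over a compact subset of $\cB$. Its Fourier series in $T$ converges in $C^\infty$. By Cauchy stability, and because $\mathcal Z$ is closed, we may assume that
\[
b^I=\sum_{\iota:\,I(\iota)=I}b_\iota(u,y)\cos(\ell_\iota T+\gamma_\iota).
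\]
Here the sum is finite, the $\ell_\iota\ge0$ are integers, the $\gamma_\iota$ are real constants, and $b_\iota\in C_c^\infty(\cB;\R^N)$.

For a positive integer $k_\iota$, set $(m_\iota,n_\iota)=(k_\iota^2\ell_\iota,k_\iota\ell_\iota)$ if $\ell_\iota>0$, and $(m_\iota,n_\iota)=(k_\iota,0)$ if $\ell_\iota=0$. In both cases $n_\iota^2/m_\iota=\ell_\iota$. Thus the $m_\iota$ can be taken distinct and arbitrarily large while the $\ell_\iota$ stay fixed.

\emph{The profile equations.} Choose $\kappa\in C_c^\infty(\cB)$ equal to $1$ on the supports of all the $b_\iota$. Let $a_\iota=\kappa\,\mathbf e_{I(\iota)}$, and let $c^0$ be the initial value of $\omega$. We look for a profile of the form
\[
W_\iota=w_\iota+\frac{\tilde w_\iota}{m_\iota},\qquad G_\iota=g_\iota+\frac{\tilde g_\iota}{m_\iota},\qquad w_\iota=\exp\big(i(\ell_\iota T+\gamma_\iota)\big)\,eb_\iota .
\]
If $\pa_ve=Ke$, then $\pa_vw_\iota=(K+i\ell_\iota)w_\iota$. So \eqref{P1} holds provided that
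\begin{equation}\label{aux}
\begin{gathered}
\pa_ve=Ke,\qquad\pa_v\tilde w_\iota=(K+i\ell_\iota)\tilde w_\iota-2i\,\cH(e\cdot a_\iota),\\
\pa_vg_\iota=Kg_\iota+K'[w_\iota]e,\qquad\pa_v\tilde g_\iota=K\tilde g_\iota+K'[\tilde w_\iota]e .
\end{gathered}
\end{equation}
We give $\tilde w_\iota$, $g_\iota$ and $\tilde g_\iota$ zero data.

The vector $w_\iota$ is a complex multiple of a real vector, so $w_\iota\wedge\overline{w_\iota}=0$. This removes the only term of size $m_\iota$ from \eqref{P2}. Also $\kappa w_\iota=w_\iota$ and $\sum_{I(\iota)=I}\re w_\iota=\chi^I$. Hence \eqref{P2} becomes
\begin{equation}\label{P3}
\cW(\zeta)=\cH(\hat\omega)+\sum_I\Big(\cH'[\chi^I](e_I)+\Gamma\big(\cH(e_I),\chi^I\big)\Big)+\sum_\iota\frac{r_\iota}{m_\iota},
\end{equation}
where
\begin{align*}
\hat\omega&=e\cdot c^0+\sum_\iota\Big(\tfrac12\im\big(w_\iota\wedge\overline{\tilde w_\iota}\big)+(\re g_\iota,e)\cdot a_\iota\Big),\\
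r_\iota&=\tfrac14\im\cH\big(\tilde w_\iota\wedge\overline{\tilde w_\iota}\big)+\cH\big((\re\tilde g_\iota,e)\cdot a_\iota\big)\\
&\qquad+\cH'[\re\tilde w_\iota](e\cdot a_\iota)+\Gamma\big(\cH(e\cdot a_\iota),\re\tilde w_\iota\big).
\end{align*}
After we substitute for $\pa_vw_\iota$ and $\pa_v\tilde w_\iota$, equations \eqref{aux} and \eqref{P3} form a wave--transport system for $(\zeta,e,\tilde w_\iota,g_\iota,\tilde g_\iota)$. The $m_\iota$ enter it only through the factors $1/m_\iota$ in \eqref{P3}.

\emph{The limiting system.} Set these factors equal to zero. Take the given pair $(\zeta,e)$, and solve the linear equations \eqref{aux} for the remaining unknowns. The terms containing $\ell_\iota$ cancel in
\[
\pa_v\big(w_\iota\wedge\overline{\tilde w_\iota}\big)=K\circ\big(w_\iota\wedge\overline{\tilde w_\iota}\big)+2i\,w_\iota\wedge\cH(e\cdot a_\iota).
\]
We also have $\pa_v(e\cdot c^0)=K\circ(e\cdot c^0)$ and
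\[
\pa_v\big((\re g_\iota,e)\cdot a_\iota\big)=K\circ\big((\re g_\iota,e)\cdot a_\iota\big)+K'[\re w_\iota]\circ(e\cdot a_\iota).
\]
It follows that $\hat\omega$ satisfies the second equation of \eqref{E2}. It has the same initial value as $\omega$, so $\hat\omega=\omega$. Then \eqref{P3}, without its last sum, is the first equation of \eqref{E2}. We have thus found an admissible solution of the limiting system with the given $\zeta$.

By Cauchy stability, for large $m_\iota$ there are profiles whose first components converge to $\zeta$ in $C^1$ as $\min m_\iota\to\infty$. By Proposition \ref{avg}, each of these first components is a limit of first components of admissible solutions of \eqref{E}. The latter belong to $\mathcal Z$ by Lemma \ref{step1}. Since $\mathcal Z$ is closed, $\zeta\in\mathcal Z$.
\end{proof}

\subsection{Proof of Proposition \ref{localprop}}

By Lemma \ref{step2}, it suffices to choose $\chi=(\chi^I)$ and $\omega$, with the required supports, so that $(0,E,\omega)$ solves \eqref{E2}.

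We have $\cW(0)=-C_0$. By \eqref{HR}, the first equation of \eqref{E2} at $(\zeta,e)=(0,E)$ takes the form
\begin{equation}\label{ode1}
\mathsf R\,\pa_v\chi=C_0+L_1(\chi,\omega),\qquad\mathsf R\psi:=\sum_{j<k}R(X,0)(E_j,E_k)\psi^{(j,k)} .
\end{equation}
The second equation takes the form
\begin{equation}\label{ode2}
\pa_v\omega=L_2(\chi,\pa_v\chi,\omega).
\end{equation}
Here $L_1$ and $L_2$ are linear maps with smooth coefficients on $\Sigma$.

The curvature is nondegenerate on the compact set $\Xi$, and $E$ is invertible. Hence $\mathsf R$ is surjective near $\Xi$. Multiplying $\mathsf R^{t}(\mathsf R\mathsf R^{t})^{-1}$ by a cutoff, we obtain a smooth matrix $\mathsf S$ on $\Sigma$ with $\mathsf R\mathsf S=\mathrm{Id}$ on $\Xi$. Consider
\[
\pa_v\chi=\mathsf S\big(C_0+L_1(\chi,\omega)\big)
\]
together with \eqref{ode2}. This is a linear system of ordinary differential equations along each ray. We solve it \emph{backwards}, starting from $\chi=0$ and $\omega=0$ at $T=0$.

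If $X\notin\Xi$, the part of the ray to the future of $X$ misses $\supp C_0$, so the solution vanishes at $X$. Thus \eqref{ode1} holds outside $\Xi$ because both sides vanish, and it holds on $\Xi$ because $\mathsf R\mathsf S=\mathrm{Id}$ there.

The functions $b^I=E^{-1}\chi^I$ and $\omega$ are smooth and supported in the compact set $\Xi\subset\cC$. Lemma \ref{step2} now gives $0\in\mathcal Z$. This proves Proposition \ref{localprop}, and with it the Main Theorem and Corollary \ref{cor}. \qed

\section{Rigidity above the exponent one half}\label{sec5}

Theorem \ref{rigid} is local. In this section $X$ denotes a point in the original coordinates. We work on a closed cube $\mathcal Q$ of side at most one, which $\Phi$ and all $\phi_n$ with large $n$ map into a relatively compact coordinate ball $\mathcal U\subset\M$.

For a one-form $\xi$ on $\mathcal U$, let
\[
(S\xi)_{ab}=\tfrac12(\pa_a\xi_b+\pa_b\xi_a)-\Gamma^c_{ab}\xi_c .
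\]
Every smooth map $\phi$ satisfies
\begin{equation}\label{current}
\pa^\mu\big(\xi(\phi)\pa_\mu\phi\big)=(S\xi)(\pa^\mu\phi,\pa_\mu\phi)+\xi(D^\mu\pa_\mu\phi).
\end{equation}
If $S\xi=0$, this is a conservation law for solutions. A general target has no such one-forms, but it has approximate ones.

\subsection{Preliminary estimates}

\begin{lemma}\label{jet}
Let $q\in\mathcal U$, let $\xi^0$ be a covector, and let $g$ be a symmetric two-tensor on $\mathcal U$. There is a one-form $\xi$, polynomial of degree at most two in $z-q$, such that $\xi(q)=\xi^0$ and $S\xi-g$ vanishes at $q$ together with its first derivatives. It depends continuously on $q$. If $\xi^0=0$, its linear coefficients are $O(|g(q)|)$ and its quadratic coefficients are $O(|g(q)|+|\pa g(q)|)$.
\end{lemma}

\begin{proof}
Translate so that $q=0$. For constants $h_{ab,c}$ symmetric in $a,b$, put
\[
\xi_b=\xi^0_b+(g_{ab}+\Gamma^c_{ab}\xi^0_c)(0)\,z^a+\tfrac12(h_{ab,c}+h_{cb,a}-h_{ac,b})z^az^c .
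\]
Then $S\xi=g$ at $0$. The quadratic part contributes $h_{ab,c}z^c+O(|z|^2)$ to $(S\xi)_{ab}$. So exactly one choice of $h$ matches the first derivatives, and it obeys the stated bound.
\end{proof}

Young's inequality \cite{Yo} states that, for $\alpha>\frac12$ and $f$ supported in an interval of length $r$,
\[
\Big|\int f\,dg\Big|\lesssim r^{2\alpha}[f]_\alpha[g]_\alpha,
\]
where $[\cdot]_\alpha$ is the H\"older seminorm on the interval. Integrating over parallel lines, we obtain, for $f$ supported in a four-dimensional cube of side $O(r)$,
\begin{equation}\label{young}
\Big|\int f\,\pa_\mu\phi\,dX\Big|\lesssim r^{3+2\alpha}[f]_\alpha[\phi]_\alpha .
\end{equation}

Let $\rho$ be the tensor product of four cubic $B$-splines, each of which is the fourfold convolution of $\mathbf 1_{[-1/2,1/2]}$. Put $\rho_{r,X}=r^{-4}\rho((\cdot-X)/r)$. These functions are nonnegative, of class $C^2$, and have integral one. Splitting each indicator function into two halves shows that $\rho_{r,X}$ is a finite convex combination of functions $\rho_{r/2,X'}$. Their supports lie in that of $\rho_{r,X}$, so $|X'-X|\lesssim r$.

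\begin{lemma}\label{sew}
Let $\phi:\mathcal Q\to\mathcal U$ be a smooth solution with $[\phi]_\alpha\le\Lambda$, where $\alpha>\frac12$. Suppose that $\supp\rho_{r,X}\subset\mathcal Q$, and that the symmetric tensor $g$ vanishes at $\phi(X)$ together with its first derivatives. Then
\[
\Big|\int\rho_{r,X}\;g(\phi)(\pa^\mu\phi,\pa_\mu\phi)\Big|\le C\,\|g\|_{C^2(\mathcal U)}\,r^{4\alpha-2},
\]
where $C$ depends only on $\alpha$, $\Lambda$ and the connection on $\mathcal U$.
\end{lemma}

\begin{proof}
Let $m(r)$ be the supremum of the left-hand side over all such $X$ and $g$ with $\|g\|_{C^2}\le1$. Since $\phi$ is smooth, $m(r)\to0$ as $r\to0$.

Fix $X$ and $g$. Let $X'$ be one of the centres in the decomposition of $\rho_{r,X}$, and put $q=\phi(X')$. Then $|g(q)|\lesssim r^{2\alpha}$ and $|\pa g(q)|\lesssim r^\alpha$. Apply Lemma \ref{jet} at $q$ with $\xi^0=0$. The resulting one-form satisfies $\|S\xi\|_{C^2}\lesssim r^\alpha$. Hence the contribution of $g-S\xi$ to the integral against $\rho_{r/2,X'}$ is at most $(1+Cr^\alpha)m(r/2)$.

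On the support of $\rho_{r/2,X'}$ we have $|\xi(\phi)|\lesssim r^{3\alpha}$ and $[\xi(\phi)]_\alpha\lesssim r^{2\alpha}$. Therefore
\[
[\pa\rho_{r/2,X'}\,\xi(\phi)]_\alpha\lesssim r^{2\alpha-5}.
\]
By \eqref{current} and \eqref{young}, the contribution of $S\xi$ has size
\[
\Big|\int\pa^\mu\rho_{r/2,X'}\;\xi(\phi)\pa_\mu\phi\Big|\lesssim r^{4\alpha-2}.
\]

Taking the convex combination over $X'$, we find
\[
m(r)\le(1+Cr^\alpha)\,m(r/2)+Cr^{4\alpha-2}.
\]
The product of the factors $1+C(2^{-j}r)^\alpha$ converges, and $4\alpha-2>0$. Iterating the inequality and using $m(2^{-j}r)\to0$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

Fix an interior point $X$ of $\mathcal Q$ and a covector $\xi^0$. Apply Lemma \ref{jet} with $g=0$ at the points $\phi_n(X)$ and $\Phi(X)$. This gives one-forms $\xi_n$ and $\xi$, with $\xi_n\to\xi$ in $C^\infty$. By \eqref{current} and Lemma \ref{sew}, applied to the tensor $S\xi_n$,
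\[
\Big|\int\pa^\mu\rho_{r,X}\;\xi_n(\phi_n)\pa_\mu\phi_n\Big|\le Cr^{4\alpha-2}
\]
for small $r$, uniformly in $n$.

By interpolation, $\phi_n\to\Phi$ in $C^{\alpha'}(\mathcal Q)$ for $\frac12<\alpha'<\alpha$. So \eqref{young} allows us to let $n\to\infty$ with $r$ fixed. After an integration by parts,
\[
\Big|\int\rho_{r,X}\;\pa^\mu\big(\xi(\Phi)\pa_\mu\Phi\big)\Big|\le Cr^{4\alpha-2}.
\]
Now let $r\to0$. Since $S\xi$ vanishes at $\Phi(X)$, identity \eqref{current} gives $\xi^0(D^\mu\pa_\mu\Phi)=0$ at $X$. The point $X$ and the covector $\xi^0$ were arbitrary, so $\Phi$ solves \eqref{WM}. \qed

\end{document}
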